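\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dive}{div}

\begin{document}

\title[Heat equation for rarely colliding particles]{Heat equation for rarely colliding particles in a Sinai billiard}
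\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study any finite number of particles moving in a Sinai billiard with finite horizon and colliding elastically with one another at distances of order $\ve$. We prove that, on the time scale $1/\ve$, their energies converge to an explicit Markov jump process. This is the rare interaction limit on which the Gaspard--Gilbert approach to Fourier's law rests. For a gas of hard spheres confined to parallel layers, we then derive the nonlinear heat equation, with conductivity proportional to the square root of the temperature, in an iterated limit and far from equilibrium. The dynamics is Hamiltonian, and only the initial condition is random. The main tool is a quantitative statement that a very small random kick does not affect the statistics of a semi-dispersing billiard.
\end{abstract}

\maketitle

\centerline{AMS classification numbers: 37C83, 37A60, 82C05, 60F17}

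\tableofcontents

\section*{Introduction}

The Lorentz gas describes a point particle bouncing among fixed convex scatterers. For a periodic configuration with finite horizon, it is one of the few mechanical systems in which a transport law has been deduced from the equations of motion. The motion is ergodic on the torus \cite{Sin} and diffusive in the plane \cite{BS}, and it satisfies a local limit theorem \cite{SV}; see \cite{DL26} for a recent survey. Several works allow the scatterers to move. Their motion is prescribed in \cite{SYZ}. In \cite{DPZ}, Demers, P\`ene and Zhang draw it at random at each collision and prove a local limit theorem. In both models the obstacles do not recoil and the particle keeps its speed, so there is no conduction of heat. For that, the moving obstacles must be mechanical bodies, as the single heavy disk of \cite{CD} is, and their randomness must be proved rather than assumed.

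The derivation of Fourier's law from mechanics is a long-standing problem \cite{BLR}. Gaspard and Gilbert \cite{GG1,GG2} proposed to solve it in two steps, for billiards of the kind introduced in \cite{BLPS}. One should first show that, when collisions between particles are rare, the energies become a Markov jump process. One should then take the hydrodynamic limit of this process. Its spectral gap was studied in \cite{GKS,Sas}. Towards the first step, B\'alint, Gilbert, N\'andori, Sz\'asz and T\'oth \cite{BGNST} identified the expected limit for a ball--piston gas, and equidistribution estimates were developed for this purpose in \cite{BNST}. The result closest to ours is due to Dolgopyat and N\'andori \cite{DN}: the time of the \emph{first} collision between two small disks in a Sinai billiard is asymptotically exponential. The difficulty in going further is that, after a collision, the conditional law of the system is singular and the particles are correlated at all small scales.

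Related limits are known for other dynamics. Dolgopyat and Liverani \cite{DoL} showed that the energies of weakly coupled Anosov geodesic flows converge to a diffusion process. Diffusive transport of a conserved quantity has been proved for coupled maps \cite{BK} and for a harmonic chain driven by an external chaotic force \cite{CLO}. Hard spheres in the Boltzmann--Grad limit lead to the Stokes--Fourier \cite{BGS} and incompressible Navier--Stokes--Fourier \cite{DHM} equations, in which the temperature is a small perturbation of a constant.

In this article we prove the rare interaction limit for particles in a Sinai billiard. It holds for any number of particles, any interaction graph and all times (Theorem~\ref{theo:jump}). We then carry out the second step for a layered gas of hard spheres, and obtain the equation
\[
\partial_t\Theta=\partial_z\big(\kappa(\Theta)\,\partial_z\Theta\big),\qquad \kappa(\Theta)=\mathrm{const}\cdot\sqrt\Theta ,
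\]
for smooth positive temperature profiles of any amplitude (Theorem~\ref{theo:heat}). We know of no earlier derivation of a nonlinear heat equation from an autonomous Hamiltonian dynamics. The limits are taken one after the other; Remark~\ref{rem:scope} says what is left open.

We use neither standard pairs nor transfer operators for the system of many particles. Instead we show that one may give the system a random kick, of size a large power of $\ve$, without changing the joint statistics of its past and future. The kick makes the conditional law given the past smooth, and the mixing of a \emph{single} particle \cite{BDL} then erases the memory. To prove that the kick is harmless, we integrate by parts in the space of pseudo-orbits. Convexity of the walls provides the required vector field, with bounds that are polynomial in the length of the orbit. The quadratic form expressing this convexity is classical, see \cite{LW}. The use of shadowing to compare perturbed and unperturbed statistics goes back, in the uniformly hyperbolic case, to \cite{Kif,Rue}; see also \cite{WHB}. The integration by parts is the one familiar from Malliavin calculus. What is new here is an estimate that requires no hyperbolicity of the interacting system.

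The article has four sections. Section~\ref{sec:nota} describes the models, and Section~\ref{sec:main} states the two limit theorems. Section~\ref{sec:kick} treats random kicks and deduces the loss of memory. The limit theorems are proved in Section~\ref{sec:proofs}. Two geometric lemmas are proved in the appendices.

\section{Notation and assumptions}\label{sec:nota}

\subsection{One particle}
Let $Q$ be the complement in $\T^2=\R^2/\mathbb Z^2$ of finitely many open convex scatterers. We assume that they have disjoint closures and $C^3$ boundaries of positive curvature, and that every line meets one of them (finite horizon). We write $|Q|$ for the area of $Q$.

The billiard flow $\varphi^t$ with unit speed preserves the uniform probability measure $\mu$ on $Q\times S^1$. There are $C,c>0$ such that, for all Lipschitz functions $\phi,\psi$ on $Q\times S^1$ and all $t\ge0$,
\begin{equation}\label{eq:mix}
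\Big|\int\phi\cdot\psi\circ\varphi^t\,d\mu-\int\phi\,d\mu\int\psi\,d\mu\Big|\le Ce^{-ct}\|\phi\|_{\rm Lip}\|\psi\|_{\rm Lip}\, .
\end{equation}
This is the theorem of Baladi, Demers and Liverani \cite{BDL}. (It suffices to know it for functions vanishing near $\partial Q$: one cuts off an exponentially thin collar and decreases $c$.) It is the only deep result on billiards that we use.

\subsection{Colliding particles}\label{sec:model}
Fix $N\ge1$ and numbers $r_{ij}=r_{ji}\ge0$ for $i\ne j$. For small $\ve>0$, set
\[
\cQ_\ve:=\{q=(q_1,\dots,q_N)\in Q^N:\ |q_i-q_j|\ge\ve r_{ij}\ \text{for all } i\ne j\}.
\]
Each particle has unit mass, moves freely in $Q$ and is reflected by the scatterers. If $r_{ij}>0$, the particles $i$ and $j$ collide when their distance equals $\ve r_{ij}$. They then exchange the components of their velocities along $q_i-q_j$. If $r_{ij}=0$, they ignore each other. The choice $r_{ij}=1$ gives $N$ hard disks of diameter $\ve$, with $Q$ the region accessible to their centers.

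Put $d:=2N$ and $\X:=\T^d\times\R^d$, with points $x=(q,v)$. Let $B_V:=\{v\in\R^d:|v|\le V\}$. The dynamics above is the billiard flow $\Phi^t$ on $\cQ_\ve\times\R^d$. It is defined almost everywhere for all times, and it preserves $|v|$ and the Lebesgue measure \cite[Chapter 6]{CFS}. We denote by $\Phi_0^t$ the \emph{free flow} on $Q^N\times\R^d$, in which the particles collide only with the scatterers.

The vector of energies is $e(x):=(|v_i|^2/2)_{1\le i\le N}$. For a function $F$ on $\X$, we let $\bar F(x)$ be the average of $F$ over all positions in $Q^N$ and all directions of the $N$ velocities, the speeds being those of $x$. Thus $\bar F$ depends only on $e(x)$.

\subsection{The energy exchange process}
Given $e\in[0,\infty)^N$ and $i\ne j$, let $\theta,\theta'$ be independent uniform angles. Write $\langle\cdot\rangle$ for the average over them, and put
\[
a:=\sqrt{2e_i}\cos\theta,\qquad b:=\sqrt{2e_j}\cos\theta' .
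\]
Let $e^{ij}$ be obtained from $e$ by adding $(b^2-a^2)/2$ to $e_i$ and subtracting it from $e_j$. We define
\begin{equation}\label{eq:gen}
\cL_{ij}g(e):=\frac{\pi}{|Q|}\Big\langle|a-b|\,\big(g(e^{ij})-g(e)\big)\Big\rangle,\qquad \cL:=\sum_{i<j}r_{ij}\cL_{ij}\, .
\end{equation}
The jumps preserve the simplex $\Delta_V:=\{e:\sum_ie_i\le V^2/2\}$, and $\cL$ is a bounded operator on $C(\Delta_V)$. Hence $\cL$ generates a unique Markov jump process.

Each $\cL_{ij}$ is bounded and symmetric on $L^2(\Delta_V,de)$. Indeed, $a$ and $b$ are the first components of two velocities $v_i,v_j$ with uniform directions, and exchanging these components preserves the measure $|a-b|\,dv_i\,dv_j$.

\subsection{A layered gas of hard spheres}\label{sec:layers}
Let $n,m\ge2$ be integers and let $0<\gamma\le1/2$. Consider $N=nm$ hard spheres of diameter $\ve$. Their centers slide without friction on $n$ horizontal copies of $Q$, with $m$ spheres on each copy. The scatterers are vertical cylinders, and consecutive layers are at distance $\ve\sqrt{1-\gamma^2}$. This is the model of Section~\ref{sec:model} with
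\[
r_{ij}=\begin{cases}1&\text{if $i$ and $j$ are in the same layer},\\ \gamma&\text{if they are in consecutive layers},\\ 0&\text{otherwise.}\end{cases}
\]
Energy travels vertically, while mass does not. Layer $k$ has macroscopic height $z_k:=(k-\frac12)/n$, and its \emph{temperature} is
\[
T_k(e):=\frac1m\sum_{i\in\text{layer }k}e_i\, .
\]

\section{Main results}\label{sec:main}

\subsection{Rare interaction limit}
Let $f$ be a probability density on $Q^N\times\R^d$. We draw $x$ from $f$ conditioned on $q\in\cQ_\ve$, and we set
\[
e^\ve(s):=e(\Phi^{s/\ve}x),\qquad s\ge0 .
\]

\begin{theo}[Markov limit for the energies]\label{theo:jump}
For every $N$, every $(r_{ij})$ and every $f$, the process $e^\ve$ converges in distribution as $\ve\to0$, in the Skorokhod space $D([0,\infty),\R^N)$. The limit is the Markov jump process with generator $\cL$, started from the law of $e(x)$ under $f$.
\end{theo}

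When only nearest neighbors on a lattice interact, the limit is the energy exchange process of \cite{GG1,GG2}, up to a constant factor in the rates. For $N$ identical disks it is a version of Kac's model \cite{Kac}, in which the directions are resampled between collisions.

\subsection{Heat equation}
Let $\Theta_0$ be a positive function on $[0,1]$ whose even $2$-periodic extension is smooth. Let $\Theta$ solve
\begin{equation}\label{eq:heat}
\partial_t\Theta=\partial_z\big(\kappa(\Theta)\partial_z\Theta\big),\qquad \kappa(\Theta):=\frac{2\sqrt{\pi\Theta}}{|Q|},
\end{equation}
with $\Theta(0,\cdot)=\Theta_0$ and $\partial_z\Theta=0$ at $z=0,1$. By the maximum principle the equation is uniformly parabolic. The solution exists for all $t\ge0$, and its even $2$-periodic extension is smooth \cite{LSU}.

We start the layered gas in local equilibrium. The positions are uniform in $\cQ_\ve$. The velocity components are independent of the positions and of each other, and in layer $k$ they are centered Gaussian with variance $\Theta_0(z_k)$. We observe the temperatures on the diffusive time scale:
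\[
\mathsf T_k(t):=T_k\Big(e\big(\Phi^{\,tn^2/(\ve\gamma m)}x\big)\Big).
\]

\begin{theo}[Nonlinear heat equation]\label{theo:heat}
For every $t_*>0$ and every $\eta>0$,
\[
\lim_{n\to\infty}\ \limsup_{m\to\infty}\ \limsup_{\gamma\to0}\ \limsup_{\ve\to0}\
\PP\Big(\sup_{t\le t_*}\max_{1\le k\le n}\big|\mathsf T_k(t)-\Theta(t,z_k)\big|>\eta\Big)=0 .
\]
\end{theo}

\begin{rem}[Fourier's law]
Energy is conserved. So the energy that has crossed the height $z$ upwards by time $t$, divided by $N$, equals $n^{-1}\sum_{z_k<z}(\mathsf T_k(0)-\mathsf T_k(t))$. By Theorem~\ref{theo:heat} it converges in probability to
\[
-\int_0^t\kappa(\Theta(s,z))\,\partial_z\Theta(s,z)\,ds .
\]
The conductivity $\kappa(T)$ is also the mean jump rate of $\cL_{ij}$ in equilibrium at temperature $T$. This is the relation between conductivity and collision frequency proposed in \cite{GG1}.
\end{rem}

\begin{rem}\label{rem:scope}
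A diagonal argument gives sequences $m_n,\gamma_n,\ve_n$ along which Theorem~\ref{theo:heat} is a single limit, but we obtain no rate for them. We do not prove the hydrodynamic limit with $m$ and $\gamma$ fixed. Our particles move on a torus with smooth scatterers, where \eqref{eq:mix} is available. The planar cells of \cite{GG1} have corners and are not treated here.
\end{rem}

\section{Random kicks}\label{sec:kick}

In this section we fix $V\ge1$ and put $W:=V+1$. The constants $C,c>0$ may change from line to line. They depend on $Q$, $N$, $(r_{ij})$ and the other fixed parameters, but not on $\ve$. We always assume that $\ve$ is small enough.

\subsection{Regular steps}
The boundary of $\cQ_\ve$ consists of \emph{walls} $\{\delta_\alpha=0\}$ of two kinds:
\begin{itemize}
\item for $\alpha=i$, $\delta_\alpha(q)$ is the signed distance from $q_i$ to $\partial Q$, positive in $Q$;
\item for $\alpha=\{i,j\}$ with $r_{ij}>0$, $\delta_\alpha(q):=(|q_i-q_j|-\ve r_{ij})/\sqrt2$.
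\end{itemize}
Each $\delta_\alpha$ is $1$-Lipschitz. On $\{|\delta_\alpha|\le c\ve\}$ it is $C^3$ and locally convex, $|\nabla\delta_\alpha|=1$, and its second and third derivatives are at most $C\ve^{-2}$.

Fix a time step $0<h\le\ve^6$. Let $U\subset\X$ be the open set of points $(q,v)$ with $|v|<W$ such that
\begin{itemize}
\item[(R1)] $\delta_\alpha(q)>h^2$ for every $\alpha$;
\item[(R2)] $\delta_\alpha(q)\le2Wh$ for at most one $\alpha$;
\item[(R3)] if there is such an $\alpha$, then $|\delta_\alpha(q+hv)|>h^2$ and $|v\cdot\nabla\delta_\alpha(q)|>h^{1/2}$.
\end{itemize}
We write tangent vectors to $\X$ as $u=(p,w)$, where $p$ is the variation of position and $w$ that of velocity.

\begin{lem}\label{lem:step}
\begin{itemize}
\item[(a)] There is a smooth function $\chi:\X\to[0,1]$, compactly supported in $U$, with $|\nabla\chi|\le Ch^{-2}$ and
\[
\Leb\{x\in\cQ_\ve\times B_{V+1/2}:\ \chi(x)<1\}\le Ch^{3/2}.
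\]
\item[(b)] The map $\Phi^h$ is $C^2$ on $U$, and its first two derivatives are bounded by $h^{-C}$.
\item[(c)] If $x\in U$ and $(p',w')=D\Phi^h(x)(p,w)$, then
\[
p'\cdot w'\ge p\cdot w+h^3|w|^2,\qquad |p'|\le|p|+|w|+|w'| .
\]
\end{itemize}
\end{lem}

The proof is in Appendix~\ref{app:step}. The free flow is the case where all $r_{ij}$ vanish. So the lemma also applies to $\Phi_0^h$, with its own set $U$ and cutoff $\chi$, and with $Q^N$ in place of $\cQ_\ve$.

\subsection{Integration by parts on pseudo-orbits}
Let $1\le K\le h^{-2}$. For $0\le k\le K$, let $f_k$ be either $\Phi^h$ or $\Phi_0^h$. Let $U_k$ and $\chi_k$ be the corresponding set and cutoff. We use Euclidean norms on sequences.

\begin{lem}[Linear shadowing]\label{lem:shadow}
Let $x_k\in U_k$ be arbitrary points. For every $\zeta=(\zeta_0,\dots,\zeta_{K-1})$, the system
\begin{equation}\label{eq:bvp}
u_{k+1}-Df_k(x_k)u_k=\zeta_k\quad(0\le k<K),\qquad p_0=p_K=0,
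\end{equation}
has a unique solution $u=(u_k)=(p_k,w_k)_{0\le k\le K}$, and $\|u\|\le h^{-C}\|\zeta\|$.
\end{lem}

\begin{proof}
There are $2dK$ equations for $2dK$ unknowns, so it is enough to prove the bound for any solution. Apply Lemma~\ref{lem:step}(c) with $(p',w')=u_{k+1}-\zeta_k$. This gives
\begin{gather*}
h^3|w_k|^2\le p_{k+1}\cdot w_{k+1}-p_k\cdot w_k+2|\zeta_k||u_{k+1}|+|\zeta_k|^2,\\
|p_{k+1}|\le|p_k|+|w_k|+|w_{k+1}|+2|\zeta_k| .
\end{gather*}
Set $S^2:=\sum_{k<K}|w_k|^2$. Summing the first inequality and using $p_0=p_K=0$, we get
\[
h^3S^2\le2\|\zeta\|\|u\|+\|\zeta\|^2 .
\]
The second inequality gives $|p_k|\le CK(S+\|\zeta\|)$ for $k<K$. By Lemma~\ref{lem:step}(b), $|w_K|\le h^{-C}|u_{K-1}|+\|\zeta\|$. Therefore $\|u\|\le h^{-C}(S+\|\zeta\|)$. It follows that $\|u\|^2\le h^{-C}(\|\zeta\|\|u\|+\|\zeta\|^2)$, which implies the bound.
\end{proof}

The space $\X$ is an abelian group. Given $x_0=(q_0,v_0)$ and kicks $\xi=(\xi_0,\dots,\xi_{K-1})\in\X^K$, we define the pseudo-orbit by
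\[
x_{k+1}:=f_k(x_k)+\xi_k .
\]
Let $H$ be a $C^1$ function with compact support in $U_0\times\dots\times U_K$. For fixed $q_0$, put
\[
\Psi(\xi):=\int H(x_0,\dots,x_K)\,dv_0 ,
\]
where the integrand is zero if some $x_k$ is not in $U_k$.

\begin{prop}\label{prop:kick}
The function $\Psi$ is $C^1$, and $\|\nabla\Psi\|\le h^{-C}\|H\|_{C^1}$ uniformly in $q_0$ and $\xi$.
\end{prop}

\begin{proof}
Let $\mathcal U$ be the open set of those $(v_0,x_1,\dots,x_K)$ for which $x_k\in U_k$ for all $0\le k\le K$. The map
\[
(v_0,x_1,\dots,x_K)\longmapsto(v_0,\xi),\qquad \xi_k=x_{k+1}-f_k(x_k),
\]
is a $C^2$ diffeomorphism from $\mathcal U$ onto an open set. It is triangular and has Jacobian $1$. In the coordinates $(v_0,\xi)$, the function $H$ is $C^1$ with compact support, so $\Psi$ is $C^1$.

Fix a unit vector $\zeta$. At each point of $\mathcal U$, let $Y$ be the solution of \eqref{eq:bvp}. Since $p_0=0$, this is a vector field on $\mathcal U$. The square matrix $\mathcal A$ of the system \eqref{eq:bvp} is a $C^1$ function of the point, and $\|D\mathcal A\|\le h^{-C}$ by Lemma~\ref{lem:step}(b). We have $Y=\mathcal A^{-1}\zeta$ and $DY=-\mathcal A^{-1}(D\mathcal A)\mathcal A^{-1}\zeta$. So Lemma~\ref{lem:shadow} bounds $Y$ and $DY$ by $h^{-C}$. The dimension of $\mathcal U$ is at most $Ch^{-2}$, and thus
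\[
|\dive(HY)|\le h^{-C}\|H\|_{C^1}.
\]
By \eqref{eq:bvp}, in the coordinates $(v_0,\xi)$ the field $Y$ has the form $(w_0,\zeta)$, with constant second component. A volume preserving change of coordinates does not change the divergence. Hence
\[
\dive(HY)=\dive_{v_0}(Hw_0)+\partial_\zeta H ,
\]
where the derivatives on the right are taken in the coordinates $(v_0,\xi)$. Integrate over $v_0$ with $\xi$ fixed. The first term on the right contributes zero, so $\partial_\zeta\Psi=\int\dive(HY)\,dv_0$. The integrand vanishes outside $B_W$, and the bound follows.
\end{proof}

\subsection{Loss of memory}
The next result is the main technical step. Conditionally on observations of the interacting past, a short run of the free flow equidistributes the positions and the directions.

\begin{theo}\label{theo:memory}
Fix $V\ge1$, $v_*>0$, $M>0$ and an integer $L\ge0$. The following holds for all small $\ve$. Let
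\[
0\le t_1\le\dots\le t_L\le t\le\ve^{-2},\qquad (\log\ve)^2\le\ell\le\ve^{-1}
\]
be integer multiples of $\ve$. Then there is a function $\cE\ge0$ on $\cQ_\ve$, with $\int\cE\,dq\le\ve^M$, which has the following property.

Let $G\in C^1(\X^{L+1})$ and $F\in C^1(\X)$ be bounded by $1$, with gradients bounded by $1/\ve$. Assume that $G$ vanishes when the velocity of its first argument is outside $B_V$, and that $F$ vanishes when $\min_i|v_i|<v_*$. Put $A(x):=G(x,\Phi^{t_1}x,\dots,\Phi^{t_L}x)$. Then, for all $q$ outside a null set,
\[
\Big|\int A(x)\,\big[F(\Phi_0^\ell\Phi^tx)-\bar F(\Phi^tx)\big]\,dv\Big|\le\cE(q),\qquad x=(q,v).
\]
Neither $\cE$ nor the null set depends on $G$ or $F$.
\end{theo}

\begin{proof}
\emph{Step 1: one kick.} Let $h:=\ve/\lceil\ve^{-2M-6}\rceil$, $k_*:=t/h$ and $K:=(t+\ell)/h$. Then $K\le h^{-2}$ and $Kh^{3/2}\le2\ve^{M+1}$. Take $f_k=\Phi^h$ for $k<k_*$, and $f_k=\Phi_0^h$ for $k\ge k_*$. Set
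\[
H(x_0,\dots,x_K):=G(x_0,x_{t_1/h},\dots,x_{t_L/h})\,F(x_K)\prod_{k=0}^K\chi_k(x_k).
\]
Then $\|H\|_{C^1}\le h^{-C}$. We use a single kick $\xi_{k_*}=\xi\in\R^{2d}$, all the others being zero, and we write $\Psi(\xi)$ for the resulting integral. By Proposition~\ref{prop:kick}, there is $C_1\ge3$ such that
\[
|\Psi(\xi)-\Psi(0)|\le h^{-C_1}|\xi| .
\]
We choose $\sigma:=h^{C_1}\ve^{M+1}$ and consider $|\xi|\le\sigma$.

\smallskip
\emph{Step 2: removing the cutoffs.} Let $\mathcal B_\xi$ be the set of $x\in\cQ_\ve\times B_V$ such that $\chi_k(x_k)<1$ for some $k$, along either the orbit without kick or the orbit with kick $\xi$. Let $b_\xi(q)$ be the measure of its section at $q$. Note that $\mathcal B_0\subset\mathcal B_\xi$.

Write $y:=\Phi_0^h\Phi^tx$. If $x\notin\mathcal B_0$, all particles of $y$ are at distance more than $h^2>\sigma$ from $\partial Q$. Hence $y+\xi\in Q^N\times B_{V+1/2}$. The two flows and the translation by $\xi$ are injective and preserve Lebesgue measure. So Lemma~\ref{lem:step}(a), applied at each step, gives
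\begin{equation}\label{eq:bad}
\int b_\xi(q)\,dq\le CKh^{3/2}\le C\ve^{M+1}.
\end{equation}
Define
\[
I_\xi(q):=\int\mathbf 1_{\{x\notin\mathcal B_0\}}\,A(x)\,F\big(\Phi_0^{\ell-h}(y+\xi)\big)\,dv .
\]
Outside $\mathcal B_\xi$, the integrands of $I_\xi$ and $\Psi(\xi)$ coincide. Hence $|I_\xi-\Psi(\xi)|\le2b_\xi$, and by Step 1
\begin{equation}\label{eq:kicked}
\Big|\int A(x)F(\Phi_0^\ell\Phi^tx)\,dv-I_\xi(q)\Big|\le5b_\xi(q)+\ve^{M+1}.
\end{equation}

\smallskip
\emph{Step 3: averaging over the kick.} Let $\rho$ be a probability density supported in $\{|\xi|\le\sigma\}$. We take it to be a product of $N$ smooth bumps, one for each particle, with $C^1$ norms at most $C\sigma^{-5}$. For $x\notin\mathcal B_0$, consider
\[
\int\rho(\xi)F\big(\Phi_0^{\ell-h}(y+\xi)\big)\,d\xi=\int_{Q^N\times\R^d}\rho(x'-y)\,F(\Phi_0^{\ell-h}x')\,dx' .
\]
Write each velocity of $x'$ in polar coordinates, and fix the $N$ speeds. If one of them is less than $v_*$, then $F\circ\Phi_0^{\ell-h}$ and $\bar F$ both vanish. Otherwise $\Phi_0^{\ell-h}$ is a product of $N$ maps $\varphi^{s}$, each with $s\ge v_*(\ell-h)$. We apply \eqref{eq:mix} to the particles one at a time, with the other variables frozen. This replaces $F\circ\Phi_0^{\ell-h}$ by $\bar F$, with an error at most $\sigma^{-C}e^{-c\ell}$. Since $\ell\ge(\log\ve)^2$ and $\sigma$ is bounded below by a fixed power of $\ve$, this error is at most $\ve^{M+1}$.

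The function $\bar F$ is $1/\ve$-Lipschitz, and $\bar F(y)=\bar F(\Phi^tx)$. So the integral above equals $\bar F(\Phi^tx)+O(\ve^{M+1})$. Averaging \eqref{eq:kicked} against $\rho$, we obtain the inequality of the theorem with
\[
\cE(q):=6\int b_\xi(q)\rho(\xi)\,d\xi+C\ve^{M+1}.
\]
This function does not depend on $G$ or $F$, and $\int\cE\le\ve^M$ by \eqref{eq:bad}.
\end{proof}

\section{Proofs of the limit theorems}\label{sec:proofs}

\subsection{Rare interaction limit: Proof of Theorem~\ref{theo:jump}}
By approximation in total variation, we may assume that $f$ is the restriction of a smooth function on $\X$ vanishing for $|v|\ge V$. We write $\E$ for the expectation over the initial point, and $x_t:=\Phi^tx$. The laws of $x_t$ and of $\Phi_0^sx_t$ are then bounded by $C\Leb$ on $Q^N\times B_V$, for all $s$ and $t$.

The flux of the measure $\Leb$, restricted to $|v|\le V$, through the walls $\{i,j\}$ is $O(\ve)$. Therefore
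\begin{equation}\label{eq:flux}
\E\big[\#\{\text{collisions between particles in a time interval of length }\tau/\ve\}\big]\le C\tau .
\end{equation}

For $r_{ij}>0$, let $\cO_{ij}$ be the set of $(y,v)\in\R^2\times\R^d$ such that $|v|<V$, no $v_k$ is zero, $|y|>r_{ij}$, and
\[
|y+s(v_i-v_j)|<r_{ij}\quad\text{for some }s\in(0,1).
\]
This bounded open set describes a pair about to collide, in units of $\ve$. The next lemma says that a collision is rarely preceded by another one a short time before. It is proved in Appendix~\ref{app:recoll}.

\begin{lem}\label{lem:recoll}
Let $\mathcal C\subset\cO_{ij}$ be compact. Let $Z_\ve$ be the set of $x\in Q^N\times\R^d$ such that
\begin{itemize}
\item $((q_i-q_j)/\ve,v)\in\mathcal C$, and
\item along the free orbit $\Phi_0^{-s}x$, $0\le s\le2(\log\ve)^2$, some pair $\{k,l\}$ with $r_{kl}>0$ comes within distance $\ve r_{kl}$.
\end{itemize}
Then $\Leb(Z_\ve)=o(\ve^2)$.
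\end{lem}

We first identify the generator.

\begin{prop}\label{prop:mart}
Let $0\le s_1\le\dots\le s_L\le s\le s'$. Let $g_1,\dots,g_L\in C^1_c(\R^N)$ and $g\in C(\Delta_V)$, and put $A:=\prod_lg_l(e^\ve(s_l))$. Then
\[
\lim_{\ve\to0}\E\Big[A\Big(g(e^\ve(s'))-g(e^\ve(s))-\int_s^{s'}\cL g(e^\ve(u))\,du\Big)\Big]=0 .
\]
\end{prop}

\begin{proof}
\emph{Step 1: the increment over a time $\ve$.} For $(y,v)\in\cO_{ij}$, let $F_{ij}(y,v)$ be the change of $g(e)$ in the collision that follows, and set $F_{ij}=0$ elsewhere. Parametrize $y=r_{ij}\omega-u(v_i-v_j)$ with $\omega\in S^1$ and $0<u<1$. This gives
\[
\int F_{ij}(y,v)\,dy=r_{ij}\int_{S^1}\big((v_j-v_i)\cdot\omega\big)_+\big(g(e')-g(e)\big)\,d\omega ,
\]
where $e'$ is the vector of energies after exchanging $a=v_i\cdot\omega$ and $b=v_j\cdot\omega$. Average over the directions of the velocities, and use the symmetry $(a,b)\mapsto(-a,-b)$. The result is $|Q|\,r_{ij}\cL_{ij}g(e)$.

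The configurations in which two different pairs are each within distance $C\ve$ have measure $O(\ve^4)$. Those in which a pair is within distance $C\ve$ and is also within $C\ve$ of $\partial Q$ have measure $O(\ve^3)$. For almost every other point of $\cQ_\ve\times B_V$,
\[
g(e(\Phi^\ve x))-g(e(x))=\sum_{i<j}F_{ij}\big((q_i-q_j)/\ve,v\big).
\]
Fix $\eta>0$, and choose $\tilde F_{ij}\in C_c^\infty(\cO_{ij})$ within $\eta$ of $F_{ij}$ in $L^1$. Put
\[
F_\ve(x):=\sum_{i<j}\tilde F_{ij}\big((q_i-q_j)/\ve,v\big).
\]
In the norm of $L^1(\cQ_\ve\times B_V)$ we then have
\begin{equation}\label{eq:L1}
\big\|g\circ e\circ\Phi^\ve-g\circ e-F_\ve\big\|+\big\|\bar F_\ve-\ve^2(\cL g)\circ e\big\|\le C\eta\ve^2+o(\ve^2),
\end{equation}
with $C$ independent of $\eta$. For the second term we used that $|Q\cap(Q-\ve y)|\to|Q|$, uniformly for bounded $y$.

\smallskip
\emph{Step 2: summation.} Let $\ell$ be the smallest multiple of $\ve$ with $\ell\ge(\log\ve)^2$. By \eqref{eq:flux}, moving an observation time of the flow by $O(\ell)$ changes the expectation by $o(1)$. We may thus assume that the times $s_l/\ve$, $s/\ve$ and $s'/\ve$ are multiples of $\ve$.

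Let $t$ run over the multiples of $\ve$ in $[s/\ve,s'/\ve-\ell)$. There are $O(\ve^{-2})$ of them. By telescoping, \eqref{eq:flux} and \eqref{eq:L1},
\begin{align}
\E\big[A\big(g(e^\ve(s'))-g(e^\ve(s))\big)\big]&=\sum_t\E\big[A\,F_\ve(x_{t+\ell})\big]+O(\eta)+o(1),\label{eq:sum1}\\
\E\Big[A\int_s^{s'}\cL g(e^\ve(u))\,du\Big]&=\sum_t\E\big[A\,\bar F_\ve(x_t)\big]+O(\eta)+o(1).\label{eq:sum2}
\end{align}

We now compare $x_{t+\ell}$ with $\Phi_0^\ell x_t$. Apply Lemma~\ref{lem:recoll} to the support of each $\tilde F_{ij}$, and let $Z$ be the union of the resulting sets. Suppose that one of the two points lies outside $Z$ and that $F_\ve$ is nonzero there. Its backward free orbit of length $\ell$ then has no contact between particles. So this orbit is also an orbit of $\Phi$, it leads back to $x_t$, and the two points coincide. Hence, uniformly in $t$,
\[
\E\big|F_\ve(x_{t+\ell})-F_\ve(\Phi_0^\ell x_t)\big|\le C\|F_\ve\|_\infty\Leb(Z)=o(\ve^2).
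\]

Up to constant factors, the functions $F_\ve$ and $f(x)\prod_lg_l(e(x^{(l)}))$, where $x^{(l)}$ is the state at time $s_l/\ve$, satisfy the hypotheses on $F$ and $G$ in Theorem~\ref{theo:memory}. Take $M=3$ and integrate over $q$. This gives, uniformly in $t$,
\[
\E\big[A\,F_\ve(\Phi_0^\ell x_t)\big]=\E\big[A\,\bar F_\ve(x_t)\big]+O(\ve^3).
\]
So the sums in \eqref{eq:sum1} and \eqref{eq:sum2} differ by $o(1)$. We conclude by letting $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:jump}]
\emph{Finite-dimensional distributions.} Keep the notation of Proposition~\ref{prop:mart}, and put $\psi_u:=\exp((s'-u)\cL)g$. Divide $[s,s']$ into intervals $[u,u+\tau]$ of equal length. By the proposition and \eqref{eq:flux},
\[
\E\big[A\,\psi_{u+\tau}(e^\ve(u+\tau))\big]=\E\big[A\,(\psi_{u+\tau}+\tau\cL\psi_{u+\tau})(e^\ve(u))\big]+O(\tau^2)+o(1).
\]
Since $\cL$ is bounded, $\psi_{u+\tau}+\tau\cL\psi_{u+\tau}=\psi_u+O(\tau^2)$. Sum over the intervals, then let $\ve\to0$ and $\tau\to0$. We obtain
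\[
\E\big[A\,g(e^\ve(s'))\big]-\E\big[A\,\big(\exp((s'-s)\cL)g\big)(e^\ve(s))\big]\longrightarrow0 .
\]
Induction on the number of observation times gives the convergence of the finite-dimensional distributions. By approximation in total variation, it holds for every density $f$.

\smallskip
\emph{Tightness.} When $f$ is bounded and supported in $|v|\le V$, the initial law is at most a constant times the uniform law on $\cQ_\ve\times B_V$. So it suffices to consider this uniform law, which is stationary.

Let $\lambda$ be the average over $\Delta_V$ of the total jump rate of $\cL$. Let $\mathcal N$ be the number of collisions between particles during $[0,\tau/\ve]$. The flux through the walls $\{i,j\}$ is given by the integral in Step 1 above, with $g(e')-g(e)$ replaced by $1$. Hence $\E[\mathcal N]\to\lambda\tau$.

The limit process jumps exactly once in $[0,\tau]$ with probability at least $\lambda\tau-C\tau^2$, and a jump almost surely changes the state. By the convergence already proved,
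\[
\liminf_{\ve\to0}\PP(\mathcal N\ge1)\ge\liminf_{\ve\to0}\PP\big(e^\ve(\tau)\ne e^\ve(0)\big)\ge\lambda\tau-C\tau^2 .
\]
Since $\PP(\mathcal N\ge2)\le\E[\mathcal N]-\PP(\mathcal N\ge1)$, we get $\limsup_\ve\PP(\mathcal N\ge2)\le C\tau^2$.

Cover a given bounded time interval by $O(1/\tau)$ overlapping intervals of length $\tau$, and use stationarity. With probability $1-O(\tau)-o(1)$, the jumps of $e^\ve$ in that interval are at least $\tau/2$ apart, and none occurs before time $\tau/2$. The process is bounded and piecewise constant, so it is tight.
\end{proof}

\subsection{Heat equation: Proof of Theorem~\ref{theo:heat}}
The supremum in Theorem~\ref{theo:heat} is a functional of the path of energies. It is continuous in the Skorokhod topology at every path with no jump at the final time. By Theorem~\ref{theo:jump}, it is therefore enough to prove the statement for the jump process $e(t)$ with generator
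\[
\frac{n^2}{\gamma m}\cL=\gamma^{-1}\cG_{\rm in}+\cG_{\rm out}\, .
\]
Here $\cG_{\rm in}$ is $n^2/m$ times the sum of the $\cL_{ij}$ over pairs in the same layer, and $\cG_{\rm out}$ is $n^2/m$ times their sum over pairs in consecutive layers.

Initially the $e_i$ are independent exponential variables, with mean $\Theta_0(z_k)$ in layer $k$. We condition on the event $\sum_ie_i\le2nm\max\Theta_0$, whose probability tends to $1$ as $m\to\infty$. The process then stays in a simplex $\Delta$, on which $T_k\le2n\max\Theta_0$. Its initial density is bounded by a constant independent of $\gamma$.

Let $P$ be the conditional expectation given $(T_1,\dots,T_n)$, for the Lebesgue measure on $\Delta$.

\begin{lem}[Local equilibrium]\label{lem:average}
Fix $n$ and $m$. For every bounded measurable function $\phi$ on $\Delta$,
\[
\lim_{\gamma\to0}\E\Big[\sup_{t\le t_*}\Big|\int_0^t(\phi-P\phi)(e(s))\,ds\Big|\Big]=0 .
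\]
\end{lem}

\begin{proof}
The operator $\cG_{\rm in}$ is bounded and symmetric on $L^2(\Delta)$. Let $g$ be in its kernel. The Dirichlet form of $g$ vanishes, so $g(e^{ij})=g(e)$ almost everywhere, for all $i,j$ in the same layer. The transferred energy $e_j\cos^2\theta'-e_i\cos^2\theta$ has a positive density on $(-e_i,e_j)$. Hence $(\partial_i-\partial_j)g=0$ in the sense of distributions. The level sets of $(T_1,\dots,T_n)$ are convex, so $g=Pg$.

It follows that $\phi-P\phi$ is orthogonal to the kernel, and lies in the closure of the range. Given $\eta>0$, we can write $\phi-P\phi=\cG_{\rm in}u+\phi'$, with $u$ bounded and $\|\phi'\|_{L^2}\le\eta$. The Lebesgue measure is stationary and the initial density is bounded. So $\phi'$ contributes at most $C\eta$, with $C$ independent of $\gamma$ and $\eta$. By Dynkin's formula,
\[
\int_0^t\cG_{\rm in}u(e(s))\,ds=\gamma\Big(u(e(t))-u(e(0))-\int_0^t\cG_{\rm out}u(e(s))\,ds-\mathcal M(t)\Big),
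\]
where $\mathcal M$ is a martingale with $\E[\mathcal M(t_*)^2]=O(1/\gamma)$. By Doob's inequality, this term contributes $O(\sqrt\gamma)$. Let $\gamma\to0$, and then $\eta\to0$.
\end{proof}

We define the mean current between two layers by
\[
\cJ(T,T'):=\kappa\Big(\frac{T+T'}2\Big)(T'-T).
\]
Below, $k'\sim k$ means that $k'\in\{1,\dots,n\}$ and $|k'-k|=1$. Let $\vartheta=(\vartheta_k)$ solve
\begin{equation}\label{eq:ode}
\dot\vartheta_k=n^2\sum_{k'\sim k}\cJ(\vartheta_k,\vartheta_{k'}),\qquad \vartheta_k(0)=\Theta_0(z_k).
\end{equation}
The function $\cJ$ is locally Lipschitz on $[0,\infty)^2$ and has the sign of $T'-T$. So the solution is global, and it stays between $\min\Theta_0$ and $\max\Theta_0$.

\begin{lem}\label{lem:lln}
For fixed $n$ and every $\eta>0$,
\[
\lim_{m\to\infty}\limsup_{\gamma\to0}\PP\Big(\sup_{t\le t_*}\max_k|T_k(e(t))-\vartheta_k(t)|>\eta\Big)=0 .
\]
\end{lem}

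\begin{proof}
Since $\cG_{\rm in}T_k=0$, we have
\[
T_k(e(t))=T_k(e(0))+\int_0^t\cG_{\rm out}T_k(e(s))\,ds+\mathcal M_k(t).
\]
Here $\mathcal M_k$ is a martingale with bracket $\int_0^t\Gamma_k(e(s))\,ds$, and
\[
\cG_{\rm out}T_k=\frac{\pi n^2}{|Q|m^2}\sum_{i,j}\Big\langle|a-b|\,\frac{b^2-a^2}2\Big\rangle,\qquad
\Gamma_k=\frac{\pi n^2}{|Q|m^3}\sum_{i,j}\Big\langle|a-b|\,\frac{(b^2-a^2)^2}4\Big\rangle .
\]
In both sums, $i$ belongs to layer $k$ and $j$ to a neighboring layer.

Distribute the energies uniformly given the temperatures, and give the particles independent uniform directions. The velocities of layer $k$ are then uniform on the sphere of radius $\sqrt{2mT_k}$ in $\R^{2m}$, and different layers are independent. Thus $a=\sqrt{T_k}\,\beta_m$ and $b=\sqrt{T_{k'}}\,\beta_m'$. Here $\beta_m$ and $\beta_m'$ are independent copies of one coordinate of a uniform point on the sphere of radius $\sqrt{2m}$. They converge to standard Gaussian variables, and all their moments are bounded in $m$. Consequently
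\[
P\Gamma_k\le C_n/m,\qquad P\cG_{\rm out}T_k=n^2\sum_{k'\sim k}\cJ_m(T_k,T_{k'}),
\]
where $\cJ_m$ converges, uniformly on compact sets, to the same expression with Gaussian $a$ and $b$.

We compute this limit. Let $a$ and $b$ be independent centered Gaussian variables with variances $T$ and $T'$, and let $D:=b-a$. Then $\E[a+b\,|\,D]=\frac{T'-T}{T+T'}D$ and $\E|D|^3=2\sqrt{2/\pi}\,(T+T')^{3/2}$. So
\[
\frac\pi{|Q|}\,\E\Big[|D|\,\frac{D(a+b)}2\Big]=\frac{\sqrt{2\pi}}{|Q|}\sqrt{T+T'}\,(T'-T)=\cJ(T,T').
\]

Now apply Lemma~\ref{lem:average} to $\cG_{\rm out}T_k$ and to $\Gamma_k$, and Doob's inequality to $\mathcal M_k$. Use also the law of large numbers at time $0$. We obtain
\[
T_k(e(t))=\Theta_0(z_k)+n^2\sum_{k'\sim k}\int_0^t\cJ(T_k,T_{k'})(e(s))\,ds+R_k(t),
\]
with $\lim_m\limsup_\gamma\E[\sup_{t\le t_*}|R_k(t)|]=0$. The temperatures are bounded independently of $m$ and $\gamma$, so Gronwall's lemma completes the proof.
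\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:heat}]
By Lemma~\ref{lem:lln}, it remains to compare $\vartheta_k(t)$ with $\Theta_k(t):=\Theta(t,z_k)$.

Extend $\Theta$ evenly and periodically. The expression $\cJ(\Theta(t,z-y/2),\Theta(t,z+y/2))$ is a smooth function of $(t,z,y)$. It is odd in $y$, with derivative $\kappa(\Theta)\partial_z\Theta$ at $y=0$, and it vanishes for $z=0$ and $z=1$. By Taylor's formula and \eqref{eq:heat}, $(\Theta_k)$ solves \eqref{eq:ode} up to an error $O(n^{-2})$ in each equation, uniformly for $t\le t_*$.

The function $\cJ$ is antisymmetric, and
\[
\partial_{T'}\cJ=\frac{\sqrt{2\pi}}{|Q|}\,\frac{T+3T'}{2\sqrt{T+T'}}\ge0 .
\]
So it is nondecreasing in $T'$ and nonincreasing in $T$. Put $D_k:=\vartheta_k-\Theta_k$. Then
\[
\cJ(\vartheta_k,\vartheta_{k+1})-\cJ(\Theta_k,\Theta_{k+1})=c^+_k(t)D_{k+1}-c^-_k(t)D_k,\qquad c_k^\pm\ge0 .
\]
Thus $(D_k)$ solves the forward equation of a birth and death chain, with a source $O(n^{-2})$ at each site and with $D_k(0)=0$. The propagator of such an equation is a contraction in $\ell^1$. Therefore $\sum_k|D_k(t)|\le C/n$ for $t\le t_*$, and the theorem follows.
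\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:step}}\label{app:step}

(a) Let $\chi$ be a mollification, at scale $h^2/4$, of the indicator of the set of points at distance more than $h^2/2$ from $\X\setminus U$. It has compact support in $U$, and $|\nabla\chi|\le Ch^{-2}$.

If $x\in\cQ_\ve\times B_{V+1/2}$ and $\chi(x)<1$, then $x$ is within $h^2$ of a point that violates (R1), (R2) or (R3). So one of the following holds for some wall $\alpha$:
\begin{enumerate}
\item $0\le\delta_\alpha(q)\le2h^2$;
\item $|\delta_\alpha(q+hv)|\le3h^2$;
\item $0\le\delta_\alpha(q)\le3Wh$ and $|v\cdot\nabla\delta_\alpha(q)|\le2h^{1/2}$;
\item $0\le\delta_\alpha(q)\le3Wh$ and $0\le\delta_{\alpha'}(q)\le3Wh$ for some $\alpha'\ne\alpha$.
\end{enumerate}
Suppose that the wall $\alpha$ involves particle $i$, and fix the other positions. For $s\le c\ve$, the set of $q_i$ with $|\delta_\alpha|\le s$ has area at most $Cs$. Hence the first two sets have measure $O(h^2)$, and the third has measure $O(h^{3/2})$. Of two different walls, one involves a particle that the other does not. Integrating over this particle first shows that the fourth set has measure $O(h^2)$.

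\smallskip
(b) Let $x\in U$. A wall with $\delta_\alpha(q)>2Wh$ cannot be reached in time $h$. Suppose that $\delta_\alpha(q)\le2Wh$ for one $\alpha$, and let $\phi(s):=\delta_\alpha(q+sv)$. On $[0,h]$, the derivative $\phi'$ varies by at most $Ch\ve^{-2}\le h^{1/2}/2$. By (R3), it has constant sign, and $|\phi'|\ge h^{1/2}/2$.

If $\phi(h)>0$, there is no collision. If $\phi(h)<0$, then $\phi$ has a unique zero $s\in(0,h)$, and $s\ge h^2/W\ge h^3$ by (R1). After the reflection $\delta_\alpha$ increases, by convexity, so there is no second collision. In this case
\[
\Phi^h(q,v)=\big(q+sv+(h-s)v^+,\,v^+\big),\qquad v^+=v-2(v\cdot\nu)\nu,\qquad \nu=\nabla\delta_\alpha(q+sv).
\]
Which of the two cases occurs is locally constant on $U$. The implicit function theorem and the bounds on $\delta_\alpha$ now give (b).

\smallskip
(c) A free flight of duration $s$ sends $(p,w)$ to $(p+sw,w)$. It increases $p\cdot w$ by $s|w|^2$.

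At a collision, let $v$ be the incoming velocity, so that $v\cdot\nu<0$. Let $R:=\mathrm{Id}-2\nu\otimes\nu$ and $\cK:=\nabla^2\delta_\alpha$. Then $\cK\ge0$ and $\cK\nu=0$. The point of impact varies by $\hat p:=p-\frac{\nu\cdot p}{\nu\cdot v}\,v$. Differentiating the law of reflection gives
\[
p^+=Rp,\qquad w^+=Rw-2(v\cdot\cK\hat p)\,\nu-2(v\cdot\nu)\,\cK\hat p .
\]
Therefore
\begin{equation}\label{eq:form}
|p^+|=|p|,\qquad p^+\cdot w^+=p\cdot w+2|v\cdot\nu|\;\hat p\cdot\cK\hat p\ \ge\ p\cdot w .
\end{equation}
A step consists of a flight of duration at least $h^3$, possibly followed by one collision and a second flight. Both inequalities of (c) follow. \qed

\section{Proof of Lemma~\ref{lem:recoll}}\label{app:recoll}

We reverse the velocities, so that the free flow runs forward and the particles $i$ and $j$ start by moving apart. We write their initial positions as $q_j=q$ and $q_i=q+\ve y$. The Lebesgue measure becomes $\ve^2$ times the Lebesgue measure in $q$, $y$, the velocities and the other positions. These parameters range over a bounded set, on which $|v|\le V$ and all speeds are at least some $v_*>0$.

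We say that a pair $\{k,l\}$ is in \emph{contact} when its distance is at most $\ve r_{kl}$. Put $\ell:=2(\log\ve)^2$. We must show that the set of parameters with a contact during $[0,\ell]$ has measure $o(1)$.

\smallskip
\emph{Pairs other than $\{i,j\}$.} Such a pair $\{k,l\}$ contains an index $k\notin\{i,j\}$. A contact implies that $|q_k(s)-q_l(s)|\le C\ve$ at some time $s\in\ve\mathbb Z\cap[0,\ell]$. Integrate first over $(q_k,v_k)$. By invariance of the Lebesgue measure, each $s$ contributes $O(\ve^2)$. The total is $O(\ve\ell)$.

\smallskip
\emph{The pair $\{i,j\}$ at large times.} Let $S_0$ be a large integer. Let $S\in[S_0,\ell]$ be an integer and put $\ve_1:=S^{-2}$, so that $\ve_1\ge\ve$ for small $\ve$. A contact during $[S,S+1]$ implies that $|q_i(s)-q_j(s)|\le C\ve_1$ at one of the $S^2+1$ multiples $s$ of $\ve_1$ in this interval.

Fix such an $s$, together with $q$, $y$ and $v_i$. This determines $q_i(s)$. We apply Theorem~\ref{theo:memory} to particle $j$ alone, with $N=1$, $L=0$, $t=0$ and $M=2$. We replace $\ve$, $\ell$, $V$ and $v_*$ there by $\ve_1$, $s$, $V+1$ and $v_*/2$. This is allowed because $(\log\ve_1)^2\le s\le\ve_1^{-1}$ when $S_0$ is large.

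Choose $G\ge0$ equal to $1$ for $|v_j|\le V$. Choose $F\ge0$ equal to $1$ when the position is within $C\ve_1$ of $q_i(s)$ and the speed is at least $v_*$, and such that $\bar F=O(\ve_1^2)$. The theorem shows that the velocities $v_j$ with $|q_i(s)-q_j(s)|\le C\ve_1$ have measure at most
\[
C\ve_1^2+\cE_s(q),\qquad\text{where}\quad\int\cE_s\,dq\le\ve_1^2 .
\]
Here it matters that $\cE_s$ does not depend on $F$, since $F$ depends on $q$. Integrate over the remaining parameters, and sum over $s$ and $S$. The contacts during $[S_0,\ell]$ have measure at most
\[
C\sum_{S\ge S_0}S^{-2}\le C/S_0 ,
\]
uniformly in small $\ve$.

\smallskip
\emph{The pair $\{i,j\}$ at bounded times.} Fix $S_0$. By dominated convergence, it is enough to show that, for almost every value of the parameters, there is no contact during $[0,S_0]$ once $\ve$ is small.

We may assume that $q\notin\partial Q$, and that the orbits of $(q,v_i)$ and $(q,v_j)$ are never tangent to $\partial Q$. There is $s_0>0$, independent of small $\ve$, such that the two particles move in straight lines during $[0,s_0]$. Their distance increases during this time, so there is no contact.

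Let $X(w)$ be the position at time $1$ of a particle started at $(q,w)$. Orbits without tangencies depend continuously on their initial data. So, as $\ve\to0$, the two trajectories converge to $X(sv_i)$ and $X(sv_j)$, uniformly for $s\in[s_0,S_0]$. It remains to prove that, for fixed $q$ and almost every $(v_i,v_j)$ as above,
\begin{equation}\label{eq:nomeet}
X(sv_i)\ne X(sv_j)\quad\text{for all }s>0 .
\end{equation}

Consider the vectors $w\ne0$ whose orbit has no tangency up to time $1$. Those with $X(w)\in\partial Q$ lie on countably many $C^1$ curves. The others form an open set on which $X$ is $C^1$. On this set $X$ is a local diffeomorphism. Indeed, take a nonzero variation of the initial velocity alone. The scalar product of the variations of position and velocity becomes positive during the first flight, and it stays positive by \eqref{eq:form}. So the variation of position at time $1$ is not zero.

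It follows that the pairs $(w,w')$ of such vectors with $X(w)=X(w')$ lie in countably many two-dimensional $C^1$ submanifolds of $\R^4$. The cone over these submanifolds has dimension at most three, hence measure zero. This proves \eqref{eq:nomeet}.

Letting $\ve\to0$ and then $S_0\to\infty$ completes the proof. \qed

\end{document}
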